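\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\Sp{\mathbb{S}}
\newcommand\VV{\mathcal{V}}
\newcommand\DD{\mathcal{D}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\dd{\mathrm{d}}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\Div{Div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Variance Cancellation, Total Divergences and the Limit Laws of Local Functionals of Random Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the local functionals of a stationary Gaussian field whose variance is of smaller order than the volume. For fields with a non-degenerate spectral density at the origin, and for random waves in every dimension, they are exactly the divergences, up to a constant, of currents that depend on finitely many derivatives of the field. We then determine the variance asymptotics and the limit law of every other local functional of a random wave, singular functionals included. In dimension at least three the limit is always Gaussian. In the plane a non-Gaussian limit also occurs, which involves a double Wiener integral over pairs of lines. It governs the fluctuations of the nodal length once the sample trispectrum is removed.
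\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{A general framework}
Let $Y:\R^d\to\R^n$ be a centered stationary Gaussian field whose matrix-valued spectral measure $\mu$ has finite moments of all orders. Fix $r\geq0$ and let $X(x)=(\partial^\alpha Y(x))_{|\alpha|\leq r}$ be the $r$-jet of $Y$. The support of $X(0)$ is a vector space $W_r$, on which $X(0)$ has a Gaussian density $\rho$. We study, as $\lambda\to+\infty$,
\[Z_\lambda(\phi)=\frac1{\lambda^{d/2}}\int_{\R^d}\phi\Big(\frac x\lambda\Big)F(X(x))\,\dd x .\]
Here $\phi$ is a \emph{test function}: it is real, nonzero, bounded and compactly supported, and $\hat\phi(k)=\int\phi(x)e^{ik\cdot x}\dd x$ satisfies
\begin{equation}\label{decay}
|\hat\phi(k)|\leq C(1+|k|)^{-(d+1)/2}.
\end{equation}
Smooth bumps and indicators of balls qualify. We work under one of two hypotheses.
\begin{itemize}
\item[(H1)] The covariance of $X$ is square integrable, and the density $\Sigma$ of $\mu$ satisfies $c\,\Id\leq\Sigma\leq C\,\Id$ near the origin. We set $\VV=\R^d$.
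\item[(H2)] $d\geq2$ and $\dd\mu=\Sigma\,\dd\sigma$, where $\sigma$ is the uniform probability measure on $\Sp^{d-1}$ and $\Sigma$ is smooth and positive definite. We set $\VV=\Sp^{d-1}$.
\end{itemize}
Under (H1), $W_r$ is the space of all jets. Under (H2), $Y$ is a \emph{random wave} and $W_r$ is the space of jets of solutions of $\Delta Y+Y=0$. The case $n=1$, $\Sigma=1$ is \emph{Berry's wave} \cite{Ber77}, which we denote by $f$.

To include nodal quantities, we take $F$ in the space $\DD_r$ of real distributions on $W_r$ such that $F\rho^{1/2}$ is tempered. Such an $F$ has a Hermite expansion $\sum_qF_q$, and
\[F_q(X(x))=I_q\big(e^{ix\cdot K}P_q\big),\qquad K=\xi_1+\dots+\xi_q,\]
where $I_q$ is the multiple integral with respect to the random spectral measure of $Y$. The \emph{symbol} $P_q(\xi_1,\dots,\xi_q)$ is a symmetric polynomial on $\VV^q$ with values in $(\C^n)^{\otimes q}$, of degree at most $r$ in each $\xi_i$. Let $S_q$ be the image under $K$ of the positive measure $q!\,\mu^{\otimes q}(P_q,P_q)$, and let $S=\sum_{q\geq1}S_q$.

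We call $F$ a \emph{local functional} if $\sup_kS(B(k,1))<\infty$. This holds for all $F\in L^2(\rho)$, and for nodal volumes and weighted counts of critical points of $f$ (Lemma \ref{geom}). Then $Z_\lambda(\phi)$ is defined as the sum in $L^2$ of its chaotic components $Z^{(q)}_\lambda(\phi)=I_q(\lambda^{d/2}\hat\phi(\lambda K)P_q)$, and
\begin{equation}\label{var}
\Var Z_\lambda(\phi)=\int\gamma_\lambda\,\dd S,\qquad\gamma_\lambda(k)=\lambda^d|\hat\phi(\lambda k)|^2 .
\end{equation}

\subsection{The cancellation theorem}
The Breuer--Major theorem \cite{BM83} does not say when its limiting variance vanishes. Gass \cite{Gas25} put formula \eqref{var} at the center of this question. He gave a spectral criterion for the positivity of each chaos of even order, and applied it to nodal volumes and critical points. Our first result settles the question for the whole functional.

For a function $G$ on $W_{r'}$, the total derivative $D_jG$ is the function on $W_{r'+1}$ given by the chain rule: its value on the jet of $Y$ at $x$ is the derivative in $x_j$ of the value of $G$. The operator $D_j$ extends to distributions, and we write $\Div G=\sum_jD_jG_j$. We also introduce the \emph{resonant sets}
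\[M_q=\{\xi\in\VV^q:\ \xi_1+\dots+\xi_q=0\}.\]

\begin{theorem}\label{thm1}
Assume (H1) or (H2). For a local functional $F$ and a test function $\phi$, the following are equivalent.
\begin{itemize}
\item[(a)] $\liminf_{\lambda\to+\infty}\Var Z_\lambda(\phi)=0$.
\item[(b)] $\lim_{\lambda\to+\infty}\Var Z_\lambda(\phi)=0$.
\item[(c)] $P_q$ vanishes on $M_q$ for every $q\geq1$.
\item[(d)] $F$ is a \emph{total divergence}: $F=F_0+\Div G$ for some $r'<\infty$ and $G_1,\dots,G_d\in\DD_{r'}$.
\end{itemize}
If $F$ is a polynomial, or is smooth with all derivatives in $L^2(\rho)$, then $G$ can be chosen of the same kind. Under (H2), these conditions imply $\Var Z_\lambda(\phi)=O(\lambda^{-1}\log\lambda)$.

The implication (a)$\Rightarrow$(d) needs no decay of correlations. It holds whenever $\dd\mu\geq c\,\Id\,\dd\xi$ near the origin, and whenever $\mu$ is carried by the sphere and $\mu\geq c\,\Id\,\sigma$.
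\end{theorem}

Thus every cancellation comes from an integration by parts that is valid for all the functions in the model. For instance, Berry's cancellation of the second chaos of the nodal length \cite{Ber02,Wig10,NPR19} reflects the identity $|\nabla f|^2-f^2=\Div(f\nabla f)$.

The statement is analogous to the theorem of Liv\v{s}ic \cite{Liv72} on coboundaries. Under (H1), the step (c)$\Rightarrow$(d) is a version of the classical description of null Lagrangians \cite[Thm.~4.7]{Olv93}, in the symbolic form of Gel'fand and Dikii \cite{GD75}. Under (H2) one cannot eliminate a single frequency, and one must divide by $K$ on a product of $q$ spheres. The difficulty is to do so with bounds on the quotients that allow summation over $q$.

\subsection{Random waves}
Limit theorems for random waves have so far been proved for particular classes of functionals. Functions of the value $f(x)$ are treated in \cite{MN24,GMT24,Gro26}, and nodal volumes and critical points in \cite{NPR19,Gas25}. Functionals dominated by their second chaos are the subject of \cite{GPS26}. The next theorem covers all local functionals. Set
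\[a(\theta)=P_2(\theta,-\theta),\qquad b(\theta,\theta')=P_4(\theta,-\theta,\theta',-\theta').\]
We say that the CLT holds if $Z_\lambda(\phi)$, centered and divided by its standard deviation, converges in law to a standard Gaussian variable $N$.

\begin{theorem}\label{thm2}
Assume (H2). Let $F$ be a local functional and $\phi$ a test function.
\begin{itemize}
\item[(1)] If $a\not\equiv0$, then $\Var Z_\lambda(\phi)\sim C(\phi)\lambda$ with $C(\phi)>0$, and the CLT holds.
\item[(2)] If $d=2$, $a\equiv0$ and $b(\theta,\theta)\not\equiv0$, then $\Var Z_\lambda(\phi)\sim C\|\phi\|_2^2\log\lambda$ with $C>0$, and the CLT holds.
\item[(3)] In all other cases $\Var Z_\lambda(\phi)\to v^2\|\phi\|_2^2$, where $v=0$ if and only if $F$ is a total divergence, and
\[Z_\lambda(\phi)-\E Z_\lambda(\phi)\longrightarrow v_0\|\phi\|_2N+\QQ(\phi)\quad\text{in law}.\]
If $d\geq3$ or $b\equiv0$, then $\QQ(\phi)=0$ and $v_0=v$. If $d=2$ and $b\not\equiv0$, then $\QQ(\phi)$ is a nonzero element of a second Wiener chaos, independent of $N$, and the limit is \textbf{not Gaussian}.
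\end{itemize}
For Berry's wave in the plane, $C=\frac{36}{\pi^2}\int_0^{2\pi}b(\theta,\theta)^2\dd\theta$ in case (2), and in case (3)
\begin{equation}\label{Q}
\QQ(\phi)=\frac6\pi\iint\frac{b(\theta,\theta')}{|\sin(\theta-\theta')|}\,\phi(\ell\cap\ell')\,B(\dd\ell)B(\dd\ell').
\end{equation}
Here $B$ is a white noise on the space of lines $\ell=\{x\cdot\theta^\perp=y\}$, $\theta\in[0,\pi)$, $y\in\R$, with control measure $\dd\theta\,\dd y$, and $\theta'$ is the direction of $\ell'$.
\end{theorem}

On the circle we identify angles with unit vectors, and $-\theta$ denotes the opposite vector. Case (1) is the regime studied in \cite{GPS26}, and is included for completeness. To our knowledge, the non-Gaussian limit \eqref{Q} is new. Its closest relative is the non-Gaussian fourth chaos of arithmetic random waves \cite{MPRW16}.

The following heuristic explains the list. The energy that the wave carries in a given direction is almost constant along lines. At scale $\lambda$ it fluctuates like a white noise on lines, with relative size $\lambda^{-1/2}$. The local mean of $F$ responds to these fluctuations, and $a$ and $b$ are its first two variations (Lemma \ref{mean}). The linear response gives case (1). The quadratic response has size $\lambda^{-1}$, which matches the central limit scale $\lambda^{-d/2}$ only for $d=2$. Nearly parallel lines make its variance diverge logarithmically, unless $b(\theta,\theta)\equiv0$.

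\subsection{Critical points and nodal length}
For scalar fields, Lemma \ref{mean} lets one compute $a$ and $b$ from the Kac--Rice formula for the mean alone. We give two applications.

\begin{corollary}\label{cor1}
Let $d\geq2$ and let $w\geq0$ be a bounded Borel function on symmetric matrices. Consider
\[Z_\lambda(\phi)=\lambda^{-d/2}\sum_{\nabla f(x)=0}\phi(x/\lambda)\,w(\nabla^2f(x)).\]
If this weighted point process has positive intensity, then $\liminf\Var Z_\lambda(\phi)>0$. If moreover $d\geq3$, the CLT holds.
\end{corollary}

Since $f=-\mathrm{tr}\,\nabla^2f$, this covers the critical points of any index with values in any set. There are no exceptional levels.

In the plane, the nodal length is asymptotically proportional to the sample trispectrum, the integral of the Hermite polynomial $H_4(f)$. This was proved in \cite{Vid21}, following \cite{MRW20} on the sphere. The remainder is smaller only by a factor $\sqrt{\log\lambda}$, and we identify its law.

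\begin{corollary}\label{cor2}
Let $d=2$, and set
\[L_\lambda=\frac1\lambda\int_{\{f=0\}}\phi(x/\lambda)\,\dd\mathcal H^1(x),\qquad T_\lambda=\frac1\lambda\int\phi(x/\lambda)H_4(f(x))\,\dd x.\]
There is $v_0>0$ such that, in law,
\[L_\lambda-\E L_\lambda+\frac{T_\lambda}{96\sqrt2}\longrightarrow v_0\|\phi\|_2N+\frac1{8\sqrt2\,\pi}\iint|\sin(\theta-\theta')|\,\phi(\ell\cap\ell')\,B(\dd\ell)B(\dd\ell'),\]
with $N$ independent of $B$. In particular the limit is not Gaussian.
\end{corollary}

\section{Hermite expansions and the spectral measure of a functional}
\subsection{Distributions}
We refer to \cite{NP12} for Wiener chaos. Tempered distributions are characterized by the polynomial growth of their coefficients in the basis of Hermite functions. Hence $\sum_qF_q$ defines an element of $\DD_r$ if and only if
\begin{equation}\label{growth}
q!\,\|P_q\|^2\leq Cq^C\qquad(q\geq1)
\end{equation}
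for some $C$, the norm being that of $L^2(\mu^{\otimes q})$. The series then converges in $\DD_r$. Decay faster than every power characterizes the smooth functions with all derivatives in $L^2(\rho)$. The operator $D_j$ is of first order with linear coefficients, so it maps $\DD_r$ continuously into $\DD_{r+1}$. On the $q$-th chaos it multiplies the symbol by $iK_j$.

\begin{lemma}\label{geom}
For Berry's wave, $\delta(f)|\nabla f|$ and $\delta(\nabla f)|\det\nabla^2f|\,w(\nabla^2f)$, with $w$ bounded and Borel, are local functionals. The variables $Z_\lambda(\phi)$ are the corresponding integrals over the nodal set and sums over critical points.
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the random measure in question. The vectors $(f(0),f(x))$ and $(\nabla f(0),\nabla f(x))$ are non-degenerate for $x\neq0$. So are $(f,\partial_ef)$ and $(\nabla f,\partial_e\nabla f)$ at one point, for every unit vector $e$. By Taylor's formula, the two-point Kac--Rice densities \cite[Ch.~6]{AW09} are then $O(|x|^{-1})$ and $O(|x|^{2-d})$ near $0$. Hence the total variation of $\mathcal Z$ on a ball is square integrable.

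Let $\psi$ be bounded with compact support, and let $U$ be a polynomial in the field that belongs to the $q$-th chaos. The weighted Kac--Rice formula gives
\[\E[\mathcal Z(\psi)U]=\int\psi(x)\big\langle F,\ \E[U\mid X(x)=\cdot\,]\,\rho\big\rangle\,\dd x=\E\Big[U\int\psi(x)F_q(X(x))\,\dd x\Big].\]
This identifies the chaotic components of $\mathcal Z(\psi)$, so $\Var\mathcal Z(\psi)=\int|\hat\psi|^2\dd S$. Taking $\psi(x)=e^{-ik\cdot x}\psi_0(x)$, with $|\hat\psi_0|\geq1$ on the unit ball, bounds $S(B(k,1))$ uniformly in $k$.
\end{proof}

\begin{lemma}\label{mean}
Let $n=1$, and let $e(\nu)$ be the pairing of $F$ with the density of the jet of a field with spectral measure $\mu+\nu$ on $\VV$. If the covariance of this jet is close enough to that of $X(0)$, then
\[e(\nu)=F_0+\sum_{p\geq1}(2p-1)!!\int P_{2p}(\xi_1,-\xi_1,\dots,\xi_p,-\xi_p)\,\dd\nu^{\otimes p}.\]
\end{lemma}
\begin{proof}
The new density divided by $\rho^{1/2}$ is a Schwartz function, so we may pair term by term. Let $l$ be a linear form on $W_r$ with symbol $P$. The new expectation of the generating function $\exp(l-\frac12\int|P|^2\dd\mu)$ of Hermite polynomials is $\exp(\frac12\int|P|^2\dd\nu)$. Expand and polarize.
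\end{proof}

\subsection{Chaoses of high order}
Let $S'\leq S$ be a positive measure. By \eqref{decay}, $\int_{|k|\geq\delta}\gamma_\lambda\,\dd S'=O(1/\lambda)$ for every $\delta>0$. Therefore, if $S'$ has a continuous density near the origin, also denoted by $S'$, then
\begin{equation}\label{approx}
\int\gamma_\lambda\,\dd S'\longrightarrow(2\pi)^d\|\phi\|_2^2\,S'(0).
\end{equation}

\begin{lemma}\label{tail}
Assume (H1) or (H2). For large $m$, the measure $S_{>m}=\sum_{q>m}S_q$ has a continuous density, which is of class $C^2$ under (H2). Moreover $S_{>m}(0)\to0$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $\Omega(x)$ be the covariance of $X(0)$ and $X(x)$, in coordinates where $X(0)$ is standard. It tends to $0$ at infinity. It is square integrable under (H1), and is $O(|x|^{-(d-1)/2})$ under (H2). The Fourier transform $C_q$ of $S_q$ is the covariance of $F_q(X)$, so \eqref{growth} gives $|C_q|\leq Cq^C\|\Omega\|^q$, with the operator norm.

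Choose an even $\chi\in C_c^\infty$ with $0\leq\chi\leq1$, equal to $1$ where $\|\Omega\|\geq1/2$. Then $S_{>m}$ is the sum of $(2\pi)^{-d}\hat\chi*S_{>m}$ and of the inverse Fourier transform of $(1-\chi)\sum_{q>m}C_q$. The first term is smooth, and its value at $0$ tends to $0$ by dominated convergence. The function $(1-\chi)\sum_{q>m}C_q$ is integrable for large $m$, and its $L^1$ norm tends to $0$. Under (H2) it remains integrable after multiplication by $|x|^2$, for large $m$.
\end{proof}

\section{Resonant sets and division by the total frequency}
Let $\VV_\C$ be $\C^d$ under (H1), and the quadric $\{\xi\in\C^d:\xi\cdot\xi=1\}$ under (H2). Let $A_q$ be the ring of polynomial functions on $\VV_\C^q$. The map $K$ makes $A_q$ a module over $R=\C[p_1,\dots,p_d]$. On the sphere, we call a configuration \emph{collinear} if $\xi_i=\pm\xi_1$ for all $i$.

\subsection{The variety of closed polygons}
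\begin{lemma}\label{alg}
\begin{itemize}
\item[(i)] For $q\geq3$, $A_q$ is a flat $R$-module.
\item[(ii)] For $q\geq1$, a polynomial that vanishes on $M_q$ lies in the ideal $(K_1,\dots,K_d)$. For the sphere and $q\geq3$, vanishing at the non-collinear points of $M_q$ is enough.
\end{itemize}
\end{lemma}
\begin{proof}
For $\VV=\R^d$, both claims follow from a linear change of variables. Consider the sphere. For $q=1$ the ideal contains $\xi\cdot\xi=1$. For $q=2$ the quotient by the ideal is $A_1$, and the real sphere is Zariski dense in $\VV_\C$. From now on $q\geq3$.

\emph{Flatness and reducedness.} The image of $\dd K$ is $\xi_1^\perp+\dots+\xi_q^\perp$, so $K$ is a submersion off the collinear set. That set has dimension $d-1$, which is at most $D=q(d-1)-d$. Hence every non-empty fibre of $K$ has pure dimension $D$. A morphism of smooth varieties with fibres of the expected dimension is flat \cite[Thm.~23.1]{Mat86}, which proves (i).

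The zero fibre $Z$ is a complete intersection in a smooth variety, hence Cohen--Macaulay. It has no collinear point if $q=3$, and $d-1<D$ if $q\geq4$. So $Z$ is generically smooth, and therefore reduced. It remains to find a real non-collinear point on each irreducible component of $Z$. Indeed, the real points near such a point form a manifold of dimension $D$, which is Zariski dense in that component.

\emph{Two special cases.} For $d=2$, write $\xi_j\in\VV_\C$ as $z_j\in\C^*$. The equations of $Z$ are $\sum z_j=\sum z_j^{-1}=0$. If $q=3$, the $z_j$ are the three roots of a polynomial $t^3-c$, so $Z$ consists of the two families of equilateral triangles. If $q=4$, they are the roots of an even polynomial, so $Z$ consists of three tori on which the $z_j$ form two opposite pairs. Each of these components has real non-collinear points.

\emph{The other cases.} We show that $Z$ is irreducible. The regular $q$-gon then provides the required point. Project $Z$ to the base $\VV_\C^{q-2}$, of dimension $D-(d-2)$, and put $p=-(\xi_1+\dots+\xi_{q-2})$. The fibre is $\{\xi\cdot\xi=1,\ 2\xi\cdot p=p\cdot p\}$. It has dimension at most $d-2$ if $p\neq0$, and dimension $d-1$ if $p=0$.

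The locus $p=0$ is empty for $q=3$. It has codimension $d-1$ for $q=4$, and $d$ for $q\geq5$. Since $(d,q)\neq(2,4)$, the part of $Z$ above it has dimension less than $D$. Consequently every component of $Z$ dominates the base.

When $p\cdot p\notin\{0,4\}$, the fibre is the non-degenerate quadric
\[\{p/2+\eta:\ \eta\cdot p=0,\ \eta\cdot\eta=1-p\cdot p/4\}.\]
It is irreducible if $d\geq3$, and then so is $Z$. If $d=2$ and $q\geq5$, then $Z$ is generically the double cover obtained by taking a square root of $(4-p\cdot p)/(p\cdot p)$. Here $p\cdot p=(\sum_{j\leq q-2}z_j)(\sum_{j\leq q-2}z_j^{-1})$. Since $q-2\geq3$, the second factor does not vanish identically on the divisor of the first. So the function has a simple pole and is not a square, and $Z$ is irreducible.
\end{proof}

\subsection{Uniform division}
\begin{lemma}\label{div}
There are $r'$ and $C$ with the following property for every $q\geq1$. Let $P$ be a polynomial on $\VV^q$ with values in $(\C^n)^{\otimes q}$, of degree at most $r$ in each variable, that vanishes on $M_q$. Then
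\[P=\sum_{j=1}^dK_jQ_j,\qquad\|Q_j\|\leq Cq^C\|P\|,\]
with $Q_j$ of degree at most $r'$ in each variable. If $P$ is symmetric, the $Q_j$ can be taken symmetric.
\end{lemma}
\begin{proof}
For each fixed $q$, this follows from Lemma \ref{alg}(ii), because $P$ ranges over a finite dimensional space. So assume $q\geq6$. Put $K'=\xi_1+\xi_2+\xi_3$ and $K''=K-K'$. Let $R$ act on $A_3$ through $K'$, and on $A_{q-3}$ through $-K''$. Both modules are flat, and
\[A_q/(K_1,\dots,K_d)=A_3\otimes_RA_{q-3}.\]

Fix a basis $(u_i)_{i\in I}$ of the polynomials in $A_3$ of degree at most $r$ in each variable. Let $\mathcal N\subset R^I$ be the module of relations $\sum_in_i(K')u_i=0$, which is finitely generated. The equational criterion for flatness \cite[Thm.~7.6]{Mat86} gives finitely many $v_l\in A_3$ and $c_{il}\in R$ such that
\begin{equation}\label{lazard}
u_i=\sum_lc_{il}(K')\,v_l,\qquad\sum_in_i\,c_{il}=0\quad\text{for all }(n_i)\in\mathcal N\text{ and all }l.
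\end{equation}
These objects do not depend on $q$.

Write $P=\sum_iu_iP^i$, where the $P^i$ depend only on $\xi_4,\dots,\xi_q$. We argue on each scalar component. By Lemma \ref{alg}(ii), $\sum_iu_i\otimes P^i=0$ in $A_3\otimes_RA_{q-3}$. Tensor the exact sequence $\mathcal N\to R^I\to A_3$ with the flat module $A_{q-3}$. We find that $(P^i)_i$ is an $A_{q-3}$-linear combination of vectors $(n_i(-K''))_i$ with $(n_i)\in\mathcal N$. By \eqref{lazard}, $\sum_ic_{il}(-K'')P^i=0$ for every $l$. Therefore
\[P=\sum_{i,l}\big(c_{il}(K')-c_{il}(-K'')\big)v_lP^i=\sum_{j=1}^dK_j\sum_{i,l}c_{il}^j(K',K'')\,v_lP^i,\]
where the $c^j_{il}$ are fixed polynomials with $c_{il}(x)-c_{il}(-y)=\sum_j(x_j+y_j)c^j_{il}(x,y)$.

This defines $Q_j$, and its degree in each variable is bounded independently of $q$. Expanding $K''$ writes the map $P\mapsto Q_j$ as a sum of $O(q^C)$ operators. Each acts on a bounded number of tensor factors by one of finitely many linear maps, and on the other factors by the isometric inclusion. This gives the norm bound. Finally, symmetrization commutes with multiplication by $K_j$ and does not increase the norm.
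\end{proof}

\section{The chaotic components of a random wave}
In this section we assume (H2). We write $Y$ as the filter by $\Sigma^{1/2}$ of a standard white noise on the sphere, and absorb the factors $\Sigma^{1/2}(\xi_i)$ into $P_q$. Then $P_q$ is a finite sum of products of smooth functions of one variable, and it has the same zeros as before. The measure $S_q$ is the image under $K$ of $w_q\,\sigma^{\otimes q}$, where $w_q=q!\,|P_q|^2$.

\subsection{Variances}
\begin{lemma}\label{dens}
On the ball $|k|\leq1/2$, the following holds.
\begin{itemize}
\item[(i)] $S_1=0$. The measure $S_2$ has density $c_d|k|^{-1}\bar a(k)+O(1)$, where $c_d>0$ and $\bar a(k)$ is the average of $|a(\eta)|^2$ over unit vectors $\eta\perp k$. If $a\equiv0$, its density is $O(|k|)$.
\item[(ii)] If $d=2$, then $S_4$ has density $(2\pi)^{-2}\beta\log(1/|k|)+O(1)$, where $\beta=\frac{36}{\pi^2}\int_0^{2\pi}|b(\theta,\theta)|^2\dd\theta$.
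\item[(iii)] Let $q\geq3$, and assume $\beta=0$ if $(d,q)=(2,4)$. Then $S_q$ has a continuous density, and $S_q(0)=0$ if and only if $P_q$ vanishes on $M_q$.
\end{itemize}
\end{lemma}
\begin{proof}
The measure $S_1$ is carried by the unit sphere. The measure $\sigma*\sigma$ has density $c|k|^{-1}(4-|k|^2)^{(d-3)/2}$. Given $K=k$, the pair $(\xi_1,\xi_2)$ equals $k/2\pm(1-|k|^2/4)^{1/2}\eta$, with $\eta$ a uniform unit vector orthogonal to $k$. This gives (i), since $w_2=O(|K|^2)$ when $a\equiv0$.

For (ii), apply stationary phase to each variable. With $x=t\omega$ and $|\omega|=1$,
\[C_4(x)=\frac1{(2\pi t)^2}\sum_{\epsilon\in\{\pm1\}^4}w_4(\epsilon_1\omega,\dots,\epsilon_4\omega)\,e^{i(\epsilon_1+\dots+\epsilon_4)(t-\pi/4)}+O(t^{-3}).\]
The remainder and the region $t\leq1$ contribute continuous functions to the density. So do the terms with $\sum\epsilon_i\neq0$. Indeed, in polar coordinates they involve $\int_1^\infty t^{-1}e^{i\kappa t}\dd t$ with $\kappa=\sum\epsilon_i-k\cdot\omega$, and $|\kappa|\geq1$. The six remaining terms add up to $36\pi^{-2}t^{-2}|b(\omega,\omega)|^2$. Since $\int_1^\infty t^{-1}e^{i\kappa t}\dd t=\log(1/|\kappa|)+O(1)$ for $0<|\kappa|\leq1$, we obtain (ii). If $\beta=0$, these six terms vanish and the density is continuous.

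For $q=3$ the density is smooth, because the critical values of $K$ have norm $1$ or $3$. In the other cases of (iii) we have $q(d-1)/2>d$, so $C_q$ is integrable and the density is continuous.

If $P_q\not\equiv0$ on $M_q$, then by Lemma \ref{alg}(ii) it is nonzero at a non-collinear point of $M_q$. There $K$ is a submersion, so $S_q(0)>0$. If $P_q\equiv0$ on $M_q$, the same lemma gives $w_q\leq C|K|^2$. The density of $\sigma^{*q}$ is $O(\log(1/|k|))$ by what precedes, so $S_q(0)=0$.
\end{proof}

\subsection{Contractions}
Until the end of this section, $\phi$ is a real function with $\hat\phi\in C_c^\infty(B(0,M))$. We write $h_q=\lambda^{d/2}\hat\phi(\lambda K)P_q$, so that $Z_\lambda^{(q)}(\phi)=I_q(h_q)$.

We use the fourth moment theorem of Nualart and Peccati in the form due to Peccati and Tudor \cite[Thms.~5.2.7 and 6.2.3]{NP12}. It states that a vector of multiple integrals of fixed orders is asymptotically Gaussian if its covariance converges and the contractions $h\otimes_ph$, $0<p<q$, of each of its symmetric kernels $h$ of order $q$ tend to zero.

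\begin{lemma}\label{contr}
For $0<p<q$ one has $\|h_q\otimes_ph_q\|\leq\varepsilon_\lambda\|h_q\|$, with $\varepsilon_\lambda$ bounded. Moreover $\varepsilon_\lambda\to0$, except possibly when $d=2$ and $(p,q)$ is $(1,2)$ or $(2,4)$.
\end{lemma}
\begin{proof}
View $h_q$ as the kernel of an operator $T$ between functions of the first $p$ variables and functions of the others. Then $\|h_q\otimes_ph_q\|\leq\|T\|\,\|h_q\|$. By Schur's test, $\|T\|^2$ is at most the supremum, over the support of the kernel, of the product of the row and column integrals of its modulus. With $n_p(k)=\sigma^{*p}(B(k,M/\lambda))$, this gives
\[\|T\|^2\leq C\lambda^d\sup n_{q-p}(k)\,n_p(k'),\]
where $k$ and $k'$ range over the supports of $\sigma^{*p}$ and $\sigma^{*(q-p)}$.

We always have $n_p\leq C\lambda^{1-d}$, so $\|T\|^2\leq C\lambda^{2-d}$. This settles $d\geq3$ and proves boundedness for $d=2$. Let $d=2$. For $p\geq3$, the bound $|\hat\sigma(x)|^p\leq C(1+|x|)^{-3/2}$ gives $n_p\leq C\lambda^{-3/2}$. Also $n_2(k)\leq C\lambda^{-2}$ when $|k|=1$. These two estimates cover all splittings $(p,q-p)$ other than $(1,1)$ and $(2,2)$.
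\end{proof}

\subsection{The fourth chaos in the plane}
\begin{lemma}\label{four}
Let $d=2$ and $b(\theta,\theta)\equiv0$. Then $Z_\lambda^{(4)}(\phi)$ converges in law to an element $\QQ(\phi)$ of a second Wiener chaos. This element is linear in $\phi$, and
\begin{equation}\label{varQ}
\Var\QQ(\phi)=\frac{18}{\pi^2}\|\phi\|_2^2\iint_{[0,2\pi]^2}\frac{|b(\theta,\theta')|^2}{|\sin(\theta-\theta')|}\,\dd\theta\,\dd\theta'.
\end{equation}
The convergence holds jointly with that of finitely many $Z^{(q)}_\lambda(\phi)$, $q\geq3$, $q\neq4$, whose limits are Gaussian and independent of $\QQ(\phi)$. For Berry's wave, $\QQ(\phi)$ is given by \eqref{Q}.
\end{lemma}
\begin{proof}
\emph{Step 1: nearly collinear configurations are negligible.} Let $t(\xi)=\max_{i,j}|\sin(\xi_i-\xi_j)|$, the differences being taken between angles. We claim that, for every $\tau>0$,
\[\sigma^{\otimes4}\{|K|\leq M/\lambda,\ \tau\leq t\leq2\tau\}\leq C\lambda^{-2}.\]
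Indeed, some pair satisfies $|\sin(\xi_i-\xi_j)|\geq\tau$. The other two variables range over a set of measure $O(\tau)$. Once they are fixed, the map $(\xi_i,\xi_j)\mapsto K$ is at most two-to-one with Jacobian at least $\tau$, which proves the claim.

By symmetry, $P_4$ vanishes at all collinear points of $M_4$. Hence $|P_4|\leq Ct$ on $\{|K|\leq1\}$. Summing over dyadic $\tau$, we find that the restriction of $h_4$ to $\{t\leq2\delta\}$ has norm $O(\delta)$, uniformly for large $\lambda$.

\emph{Step 2: rescaling near the resonances.} For $g\in C_c(\Sp^1\times\R;\C^n\otimes\C^n)$, define a kernel of order two by
\[U_\lambda g(R_{s/\lambda}\theta,-\theta)=2\pi\sqrt\lambda\,g(\theta,s),\]
where $R_\alpha$ is the rotation of angle $\alpha$. For large $\lambda$, its norm in $L^2(\sigma^{\otimes2})$ equals that of $g$ in $L^2(\dd\theta\,\dd s)$. Set
\[g_\phi(\theta,s;\theta',s')=(2\pi)^{-2}\,\hat\phi(s\theta^\perp+s'\theta'^\perp)\,b(\theta,\theta').\]
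Integration in $(s,s')$ gives
\[\|g_\phi\|^2=(2\pi)^{-2}\|\phi\|_2^2\iint\frac{|b(\theta,\theta')|^2}{|\sin(\theta-\theta')|}\,\dd\theta\,\dd\theta'.\]
This is finite because $|b|\leq C|\sin(\theta-\theta')|$. Let $g^\delta$ be the product of $g_\phi$ with a continuous cutoff equal to $0$ for $|\sin(\theta-\theta')|\leq\delta$ and to $1$ for $|\sin(\theta-\theta')|\geq2\delta$. It has compact support, and $\|g_\phi-g^\delta\|=O(\delta)$.

On $\{t\geq\delta\}$ the map $K$ is a submersion. So the support of $h_4$ in this region lies within $O_\delta(1/\lambda)$ of $M_4$, whose three tori are disjoint there. Near the first torus, write $\xi=(R_{s/\lambda}\theta,-\theta,R_{s'/\lambda}\theta',-\theta')$. For bounded $s,s'$,
\[\lambda K=s\theta^\perp+s'\theta'^\perp+O(1/\lambda),\qquad P_4=b(\theta,\theta')+O(1/\lambda).\]
Together with Step 1, this shows that $h_4$ is within $C\delta+o(1)$ in $L^2$ of the sum of three permuted copies of $(U_\lambda\otimes U_\lambda)g^\delta$. These copies have disjoint supports. Consequently $\Var Z_\lambda^{(4)}(\phi)\to4!\cdot3\,\|g_\phi\|^2$, which is the right-hand side of \eqref{varQ}.

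Now approximate $g^\delta$ in $L^2$ by a finite sum $\sum_jg_j\otimes g_j'$ of continuous, compactly supported functions. Up to an $L^2$ error whose upper limit is arbitrarily small, $Z^{(4)}_\lambda(\phi)$ equals
\begin{equation}\label{finite}
3\sum_jI_4(U_\lambda g_j\otimes U_\lambda g_j').
\end{equation}

\emph{Step 3: the limit.} By Schur's test, $U_\lambda g$ has operator norm $O(\lambda^{-1/2})$. So the first contraction of any two such kernels tends to zero. The isometry property of $I_2$ gives
\begin{equation}\label{cov}
\E[I_2(U_\lambda g)I_2(U_\lambda g')]\longrightarrow\iint g(\theta,s)\cdot\big[g'(-\theta,s)+g'(\theta,-s)^T\big]\,\dd\theta\,\dd s .
\end{equation}
The family of variables $I_2(U_\lambda g)$ is closed under complex conjugation. By the fourth moment theorem, it converges to a centered Gaussian process $\mathcal W(g)$. By Lemmas \ref{dens} and \ref{contr}, this convergence is joint with that of the $Z^{(q)}_\lambda(\phi)$, $q\geq3$, $q\neq4$. Their limits are orthogonal to $\mathcal W$ and jointly Gaussian with it, hence independent of it.

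By the product formula,
\[I_4(U_\lambda g\otimes U_\lambda g')=I_2(U_\lambda g)I_2(U_\lambda g')-\E[I_2(U_\lambda g)I_2(U_\lambda g')]+o(1)\quad\text{in }L^2.\]
So \eqref{finite} converges to $3\sum_j:\!\mathcal W(g_j)\mathcal W(g'_j)\!:$. Since $\mathcal W$ is bounded on $L^2$, this Wick product extends continuously to $L^2$ kernels. Letting the approximation error tend to zero, we obtain $\QQ(\phi)=3:\!\mathcal W\otimes\mathcal W\!:(g_\phi)$. Variances converge by hypercontractivity.

Finally let $n=1$ and $\Sigma=1$. Write $g(\theta,s)=\int G(\theta,y)e^{isy}\dd y$, and put $G^-(\theta,y)=G(-\theta,-y)$. Then \eqref{cov} is the covariance of $\sqrt{2\pi}\,B(G+G^-)$. In the variables $y=x\cdot\theta^\perp$ and $y'=x\cdot\theta'^\perp$, the kernel $g_\phi$ corresponds to
\[(2\pi)^{-2}\,b(\theta,\theta')\,\phi(\ell\cap\ell')/|\sin(\theta-\theta')|.\]
This function does not depend on the orientations of $\ell$ and $\ell'$. We get \eqref{Q}, with the constant $3\cdot2\pi\cdot4\cdot(2\pi)^{-2}=6/\pi$.
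\end{proof}

\section{Proofs of the main theorems}
\subsection{Proof of Theorem \ref{thm1}}
\emph{(a)$\Rightarrow$(c).} Suppose that $P_q\not\equiv0$ on $M_q$. If $\VV=\R^d$, then $P_q$ is nonzero at points of $M_q$ arbitrarily close to the origin. So $S_q$ dominates a positive multiple of the Lebesgue measure near $0$, and $\liminf\Var Z^{(q)}_\lambda(\phi)>0$.

If $\VV$ is the sphere, the same conclusion follows from Lemma \ref{dens}. For $q=2$ we use that $\hat\phi$ is analytic, hence nonzero almost everywhere. For a fixed polynomial $P_q$, the measure $S_q$ is increasing in $\mu$. So only the lower bounds on $\mu$ have been used.

\emph{(c)$\Rightarrow$(d).} Lemma \ref{div} gives $P_q=\sum_jK_jQ_{q,j}$, with $r'$ independent of $q$. By \eqref{growth}, the symbols $(-iQ_{q,j})_{q\geq1}$ define a complex distribution whose real part $G_j$ belongs to $\DD_{r'}$. Comparing Hermite expansions gives $F=F_0+\Div G$. The bounds of Lemma \ref{div} also preserve finite expansions and rapid decay, which gives the statement on regularity. No decay of correlations is used here.

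\emph{(d)$\Rightarrow$(c).} The symbols of $\Div G$ lie in the ideal $(K_1,\dots,K_d)$.

\emph{(c)$\Rightarrow$(b).} By \eqref{approx} and Lemma \ref{tail}, it is enough to treat each chaos separately. Under (H2), apply Lemma \ref{dens}. Under (H1), the density of $S_1$ is $O(|k|^2)$ near $0$. For $q\geq2$, the density of $S_q$ is a finite sum of $q$-fold convolutions of functions in $L^1\cap L^2$. It is therefore continuous, and its value at $0$ is an integral over $M_q$ of a quadratic form in $P_q$, which vanishes. The implication (b)$\Rightarrow$(a) is trivial.

It remains to prove the rate under (H2) and (c). Fix a large $m$. The density $S_{>m}$ is non-negative, of class $C^2$, and zero at the origin by (b) and \eqref{approx}. So it is $O(|k|^2)$. For $q\leq m$ we have $w_q\leq C|K|^2$ and $\sigma^{*q}(B(0,\varepsilon))\leq C\varepsilon^{d-1}$. Hence $S(B(0,\varepsilon))\leq C\varepsilon^{d+1}$ for $\varepsilon\leq1$. By \eqref{decay}, the ball $|k|\leq1/\lambda$, each dyadic shell between $1/\lambda$ and $1$, and the region $|k|\geq1$ each contribute $O(1/\lambda)$ to \eqref{var}. \qed

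\subsection{Proof of Theorem \ref{thm2}}
The variance asymptotics follow from \eqref{var}, \eqref{approx} and Lemmas \ref{tail} and \ref{dens}.
\begin{itemize}
\item In case (1), $C(\phi)=c_d\int|\hat\phi(k)|^2|k|^{-1}\bar a(k)\,\dd k>0$, and the chaoses other than the second contribute $O(\log\lambda)$.
\item In case (2), $C=\beta$, and the chaoses other than the fourth contribute $O(1)$.
\item In case (3), the first two chaoses tend to $0$ in $L^2$, and $v^2=(2\pi)^d\sum_{q\geq3}S_q(0)<\infty$. By Theorem \ref{thm1}, $v=0$ exactly when $F$ is a total divergence.
\end{itemize}

For the limit laws, Lemma \ref{tail} lets us keep only finitely many chaoses. Define $\phi_\varepsilon$ by $\hat\phi_\varepsilon(k)=\chi(\varepsilon k)\hat\phi(k)$, where $\chi\in C_c^\infty$ is real, even and equal to $1$ near $0$. For a single chaos, the asymptotics above use only \eqref{decay}, so they apply to $\phi-\phi_\varepsilon$. The resulting constants tend to $0$ with $\varepsilon$. We may therefore assume $\hat\phi\in C_c^\infty$.

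In cases (1) and (2), the norm $\|h_q\|$ of the dominant kernel tends to infinity. By Lemma \ref{contr}, its contractions are $O(\|h_q\|)=o(\|h_q\|^2)$, and the fourth moment theorem gives the CLT.

In case (3) with $d\geq3$, all contractions tend to $0$, so the limit is Gaussian. In case (3) with $d=2$, apply Lemma \ref{four}. It gives the stated limit, with
\[v_0^2=(2\pi)^2\sum_{q\geq3,\ q\neq4}S_q(0).\]
By \eqref{varQ}, $\QQ$ extends to all $\phi\in L^2$, and $\QQ(\phi)\neq0$ exactly when $b\not\equiv0$. A nonzero element of a second chaos has a positive fourth cumulant. Adding an independent Gaussian variable does not change this cumulant, so the limit is then not Gaussian. \qed

\subsection{Proofs of the corollaries}
\subsubsection{Proof of Corollary \ref{cor1}}
By Lemma \ref{geom} and Theorems \ref{thm1} and \ref{thm2}, it suffices to show that (c) fails. Let $\sigma_\varepsilon$ be the uniform probability measure on the two caps of radius $\varepsilon$ around $\pm e_1$. For $t\in[0,1]$, the field with spectral measure $(1-t)\sigma+t\sigma_\varepsilon$ has a non-degenerate $2$-jet in $W_2$. The intensity of the weighted critical points is therefore analytic in $t$. If (c) holds, Lemma \ref{mean} shows that it is constant near $t=0$, hence on $[0,1]$.

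At $t=1$, a derivative of the field that involves $j$ differentiations transverse to $e_1$ has size $O(\varepsilon^j)$. The covariance of the gradient has determinant of order $\varepsilon^{2(d-1)}$. The Hessian is independent of the gradient, and the expected modulus of its determinant is $O(\varepsilon^{2(d-1)})$. By the Kac--Rice formula, the intensity is $O(\varepsilon^{d-1})$. Letting $\varepsilon\to0$ contradicts its positivity at $t=0$. \qed

\subsubsection{Proof of Corollary \ref{cor2}}
Let $\nu$ be a small symmetric signed measure on the circle, with $\sigma+\nu\geq0$. Put $t=1+\nu(\Sp^1)$ and $c=\int e^{2i\theta}\dd\nu$. The field with spectral measure $\sigma+\nu$ has variance $t$, and the covariance of its gradient has eigenvalues $(t\pm|c|)/2$. Its mean nodal length per unit area is
\[e(\nu)=\frac1{2\sqrt2}\int_0^{2\pi}\sqrt{1+\frac{|c|}t\cos2\psi}\ \frac{\dd\psi}{2\pi}=\frac1{2\sqrt2}\Big(1-\frac{|c|^2}{16t^2}+O(|c|^4)\Big).\]
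By Lemma \ref{mean}, the nodal length has $a\equiv0$ and $b(\theta,\theta')=-\cos(2(\theta-\theta'))/(96\sqrt2)$. The term of order three in $\nu$ is a nonzero multiple of $\nu(\Sp^1)|c|^2$, so $P_6\not\equiv0$ on $M_6$.

The symbol of $H_4(f)$ is $1$. Hence $F=\delta(f)|\nabla f|+H_4(f)/(96\sqrt2)$ has
\[a\equiv0,\qquad b(\theta,\theta')=\frac{\sin^2(\theta-\theta')}{48\sqrt2}.\]
This is the non-Gaussian alternative in case (3) of Theorem \ref{thm2}, and \eqref{Q} gives the stated double integral. Finally $v_0>0$, because $S_6(0)>0$ by Lemma \ref{dens}. \qed

\end{document}
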